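\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BH}{{\mathbb H}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BT}{{\mathbb T}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\End}{{\mathrm{End}}}
\newcommand{\Sel}{{\mathrm{Sel}}}
\newcommand{\Frob}{{\mathrm{Frob}}}
\newcommand{\Lie}{{\mathrm{Lie}}}
\newcommand{\Ta}{{\mathrm{Ta}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
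\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The multiplicity problem for Eisenstein primes]{A solution of the multiplicity problem for odd ordinary Eisenstein primes of $J_0(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the Galois module $J_0(N)[\fm]$ for every level $N$ and every ordinary Eisenstein maximal ideal $\fm$ of odd residue characteristic $p$. This settles the multiplicity problem for all Eisenstein primes with $p$ odd and $p^2\nmid N$, decides when the completed Hecke algebra is Gorenstein, and proves a conjecture of Yoo. We use the unbounded denominators theorem \cite{CDT} to locate the Tate module of $J_0(N)$ among the Galois stable lattices, and the theorem of Mazur and Wiles \cite{MW} to show that every Selmer class occurs in the lattice generated by its multiplicative part.
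\end{abstract}

\maketitle

\section{Introduction}

Let $J=J_0(N)$, let $\BT\subset\End(J)$ be the ring generated by all the Hecke operators, and let $\fm$ be a maximal ideal of $\BT$ with residue field $k$ of characteristic $p$. The multiplicity problem asks for the structure of the Galois module $J[\fm]$. If the associated representation $\rho_\fm$ is irreducible and $p\nmid 2N$, then $J[\fm]\cong\rho_\fm$ \cite{Mazur,Ribet90}. If $\rho_\fm$ is reducible, $\fm$ is called an Eisenstein prime. In 1977, Mazur \cite{Mazur} proved that $J[\fm]$ is still two-dimensional in this case when $N$ is prime.

For composite $N$ the dimension can be larger, and it has been known only in special cases. For squarefree $N$ and $p\nmid 6N$, Ribet and Yoo gave upper bounds, and exact values under extra hypotheses (see \cite{Yoo1} and the introduction of \cite{Yoo3}). Wake and Wang-Erickson \cite[\S1.6]{WWE} computed the dimension for certain squarefree levels and $p\geq5$ by means of $R=\BT$ theorems, which proved a conjecture of Calegari and Ribet. For $N$ not squarefree and $p\nmid 6N$, Yoo \cite{Yoo3} treated most of the ideals for which $\rho_\fm$ contains the trivial character. He proposed a conjecture at level $qr^2$ which would give the missing ones \cite[Conjecture 1.4]{Yoo3}, and raised the question of the other Eisenstein primes \cite[Remark 1.8]{Yoo3}. We give one answer for all these cases, including $p=3$ and $p\,\|\,N$.

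Throughout, $p$ is odd and $\fm$ is Eisenstein and ordinary, that is, $T_p\notin\fm$. Ordinarity is automatic if $p\nmid N$ \cite[Theorem 2.6]{Ed92}. Let $\omega$ be the mod $p$ cyclotomic character. Then
\[\rho_\fm=\chi\oplus\bar\chi\omega\]
for a unique character $\chi$ unramified at $p$, where $\bar\chi$ denotes its inverse. We also view $\chi$ and $\bar\chi$ as primitive Dirichlet characters. For a prime $\ell\mid N$ we write $U_\ell$ for $T_\ell$, and $u_\ell$ for its image in $k$. Put
\[\cD=\{\ell\mid N:\ \ell\neq p,\ \text{and}\ u_\ell=0\ \text{or}\ u_\ell=\ell\bar\chi(\ell)\},\]
and let $\Sel_\cD\subset H^1(\BQ,k(\chi^2\omega^{-1}))$ be the space of classes unramified at every prime outside $\cD$, including $p$.

We call $\fm$ \emph{exceptional} if $\chi=1$ and $u_\ell=\ell$ for all $\ell\mid N$. If $\fm$ is exceptional and exactly one prime $\ell\mid N$ is $1$ modulo $p$, let $\Sel_\fm$ be the space of classes in $\Sel_\cD$ which are trivial over $\BQ_\ell$. In every other case let $\Sel_\fm=\Sel_\cD$. Finally, for a subspace $Y$ of $H^1(\BQ,k(\chi^2\omega^{-1}))$, let
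\[0\longrightarrow k(\chi)\longrightarrow V(Y)\longrightarrow Y\otimes_kk(\bar\chi\omega)\longrightarrow0\]
be the universal extension, whose pullback along each $y\in Y$ has class $y$.

\begin{theorem}\label{main}
Let $N$ be arbitrary, let $\fm$ be an ordinary Eisenstein prime of odd residue characteristic $p$, and let $\Sigma\subset J$ be the Shimura subgroup. Then
\[J[\fm]\cong \Sigma[\fm]\oplus V(\Sel_\fm)\]
as Galois modules over $k$. Here $\Sigma[\fm]=\Sigma[p]$ if $\fm$ is exceptional, and $\Sigma[\fm]=0$ otherwise. The ring $\BT_\fm$ is Gorenstein if and only if $\dim_k\Sigma[\fm]+\dim_k\Sel_\fm=1$.
\end{theorem}

A nonordinary Eisenstein prime with $p\,\|\,N$ has the same kernel as an ordinary one of level $N/p$ (Remark \ref{nonord}). So the cases left open are $p=2$, and $p^2\mid N$ with $U_p\in\fm$. For $\chi=1$ the Selmer group is explicit; see Lemma \ref{explicit}, which also covers $p=3$.

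\begin{corollary}\label{rational}
Assume $\chi=1$ and $p\geq5$. Let $s$ be the number of $\ell\in\cD$ with $\ell\equiv\pm1\bmod p$, and let $s_1$ be the number of those with $\ell\equiv1\bmod p$.
\begin{enumerate}
\item If $\fm$ is not exceptional, then $\dim J[\fm]=1+s$.
\item If $\fm$ is exceptional and $s_1\geq2$, then $\dim J[\fm]=1+s+s_1$.
\item If $\fm$ is exceptional and $s_1=1$, let $\ell\mid N$ be the prime which is $1$ modulo $p$. Then $\dim J[\fm]=1+s$ if every class in $\Sel_{\cD\smallsetminus\{\ell\}}$ is trivial over $\BQ_\ell$, and $\dim J[\fm]=s$ otherwise.
\end{enumerate}
In particular Yoo's conjecture holds: if $N=qr^2$ for primes with $r\equiv-q\equiv1\bmod p$, and $u_q=-1$, $u_r=0$, then $\dim J[\fm]=3$.
\end{corollary}

Part (3) is due to Wake and Wang-Erickson, and our proof of it is different.

Let us describe the proof. The $\fm$-adic Tate module $H$ of $J$ has a multiplicative part at $p$, which is free of rank one over $\BT_\fm$ by an argument of Mazur. Let $L$ be the Galois stable lattice which it generates. We first show that $H/L$ is dual to the $\fm$-part of $\Sigma$. The reason is that the covering of $X_0(N)$ defined by $L$ has coordinates with integral $q$-expansions, so it is a congruence covering. The technique of combining \cite{CDT} with Wohlfahrt's theorem in this way is due to Yin \cite[Proposition 8.1]{Yin}. Chi, Liu and Nie \cite{CLN} applied it to isogenies of elliptic curves, and Proposition \ref{lift} is their argument for abelian varieties. For subgroups of $J$ isomorphic to $\mu_n$ the corresponding result is a theorem of Vatsal \cite{Vatsal}.

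Next we show that $L/\fm L$ contains every class of $\Sel_\cD$. The lower bounds in \cite{Yoo3} are obtained by raising the level. We count instead, comparing an Eisenstein congruence with the size of a Selmer group. The cocycle and the Fitting ideal bound which we use come from \cite{Ribet76,MW,Wiles90}. Ohta \cite{Ohta} combined them with the study of $\mu$-type subgroups in the Iwasawa theory of $J_1(N)$. This proves the theorem when $\fm$ is not exceptional. For exceptional $\fm$ it remains to decide which classes survive in $H/\fm H$.

The sections are arranged as follows. Section 2 collects known facts and bounds the Selmer group. Section 3 describes the Tate module, and section 4 computes $H/L$. In section 5 we construct the Eisenstein congruence. The theorem is proved in section 6 for nonexceptional ideals and in section 7 for exceptional ones. Section 8 contains examples.

\section{Preliminary}

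Let $G=\Gal(\overline\BQ/\BQ)$, with decomposition and inertia groups $G_\ell\supset I_\ell$, and let $\kappa$ be the $p$-adic cyclotomic character. Let $\CO=W(k)$, with fraction field $K$ and valuation $v$. We identify $\chi$ with its Teichm\"uller lift, and we fix embeddings of $\overline\BQ$ in $\BC$ and $\overline K$. From now on $r$ denotes a prime not dividing the level.

The Hecke operators act on $J$ by Picard functoriality, so that the action on $H_1(J,\BC)=H^1(X_0(N),\BC)$ extends the usual action on cusp forms. Let $\alpha,\beta:X_0(M\ell)\to X_0(M)$ be the maps $z\mapsto z$ and $z\mapsto\ell z$. The pullbacks $\alpha^*,\beta^*$ commute with the Hecke operators at primes other than $\ell$. If $\ell\nmid M$, then
\begin{equation}\label{degen}
U_\ell\alpha^*=\alpha^*T_\ell-\beta^*,\qquad U_\ell\beta^*=\ell\alpha^*.
\end{equation}
Recall that $\Sigma=\Sigma(N)$ is the kernel of $J_0(N)\to J_1(N)$. We will use the following three results.

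\begin{proposition}\label{known}
\leavevmode
\begin{enumerate}
\item \textup{(Ling--Oesterl\'e \cite{LO})} The group $\Sigma$ is Cartier dual to a constant group $\Sigma^\vee$, and it is stable under $w_N$. On $\Sigma$ we have $T_r=r+1$ and $U_\ell=\ell$. If $p\nmid N$, then
\[\Sigma^\vee\otimes\BZ_p\cong\bigoplus_{\ell\mid N}\BZ_p/(\ell-1),\]
except that each $\ell-1$ is replaced by $(\ell-1)/3$ when $p=3$ and all $\ell\mid N$ are $1$ modulo $3$.
\item \textup{(Ribet \cite[Theorem 4.3]{Ribet84})} If $\ell\nmid M$, the kernel of the map $(x,y)\mapsto\alpha^*x+\beta^*y$ from $J_0(M)^2$ to $J_0(M\ell)$ is $\{(x,-x):x\in\Sigma(M)\}$.
\item \textup{(Yoo \cite[Proposition 2.13]{Yoo1}, \cite[Theorem 1.3]{Yoo2})} Let $N$ be squarefree, let $\ell\mid N$, and let $C_\ell\in J(\BQ)$ be the class of the cuspidal divisor $(0)-(1/\ell)$. On $C_\ell$ we have $T_r=r+1$, $U_\ell=1$, and $U_{\ell'}=\ell'$ for $\ell'\mid N/\ell$. Up to a power of $2$, its order is the numerator of
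\[\frac{\ell-1}{24}\prod_{\ell'\mid N/\ell}(\ell'^2-1).\]
\end{enumerate}
\end{proposition}

Part (1) gives the description of $\Sigma[\fm]$ in Theorem \ref{main}. Note that $p\nmid N$ for exceptional $\fm$, since $\fm$ is ordinary.

Suppose $\ell^2\mid N$, where $\ell=p$ is allowed. Then $\alpha^*:J_0(N/\ell)\to J$ commutes with all Hecke operators, and $\alpha^*\beta_*$ and $\beta_*\alpha^*$ are the operators $U_\ell$ of the two levels. If $U_\ell\notin\fm$, it follows that $\alpha^*$ is an isomorphism on $\fm$-primary torsion. The right side of Theorem \ref{main} is also the same at the two levels. So we may and do assume that
\begin{equation}\label{reduced}
\ell^2\mid N\ \Longrightarrow\ u_\ell=0.
\end{equation}
In particular $p^2\nmid N$.

Next we bound the Selmer group. Let $\psi$ be the primitive character attached to $\chi^2$, which is even. Put
\[M_\psi=(K/\CO)(\psi\kappa^{-1}),\qquad \lambda=L(-1,\bar\psi)\prod_{\ell\in\cD}(\ell^2-\psi(\ell)).\]
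Let $\Sel_\cD(M_\psi)$ be the group of classes in $H^1(\BQ,M_\psi)$ unramified outside $\cD$. The next two statements hold for any finite set $\cD$ of primes different from $p$.

\begin{proposition}\label{selmer}
The $\CO$-module $\Sel_\cD(M_\psi)$ has length at most $\max(v(\lambda),0)$, and its $p$-torsion is $\Sel_\cD$.
\end{proposition}
\begin{proof}
We have $M_\psi^G=0$, and the invariants of any inertia group are $0$ or $M_\psi$, so they are divisible. This gives the second assertion. For the first, use the exact sequence
\begin{equation}\label{loc}
0\longrightarrow\Sel_\emptyset(M_\psi)\longrightarrow\Sel_\cD(M_\psi)\longrightarrow\bigoplus_{\ell\in\cD}H^1(I_\ell,M_\psi)^{G_\ell}.
\end{equation}
The group $H^1(I_\ell,M_\psi)$ is zero if $\psi$ is ramified at $\ell$, and is $(K/\CO)(\psi\kappa^{-2})$ otherwise. So the term at $\ell$ is cyclic of length $v(\ell^2-\psi(\ell))$.

Assume $(p,\psi)\neq(3,1)$. Then $\theta=\psi\omega^{-1}$ is odd, of order prime to $p$, and different from $\omega$. Let $X$ be the unramified Iwasawa module of the cyclotomic $\BZ_p$-extension of the field cut out by $\psi$ and $\omega$. Restriction embeds $\Sel_\emptyset(M_\psi)$ in $\Hom_G(X,M_\psi)$. The $\theta$-part of $X$ has no nonzero finite submodule \cite[Proposition 13.28]{Wash}, and its characteristic ideal is given by $L_p(s,\bar\theta\omega)$ \cite{MW}. Hence $\Hom_G(X,M_\psi)$ has length
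\[v(L_p(-1,\bar\psi\omega^2))=v(L(-1,\bar\psi)),\]
and the bound follows.

If $p=3$ and $\psi=1$, then $\Sel_\emptyset(M_\psi)=0$ since $\BQ(\sqrt{-3})$ has class number one. As $\zeta(-1)=-1/12$, it suffices to show that the last map in \eqref{loc} is not onto when $\cD\neq\emptyset$. Let $y\in H^1(\BQ,\BZ_3(2))$ be the image of a generator of $H^0(\BQ,\BQ_3/\BZ_3(2))\cong\BZ/3$. It is nonzero over every $\BQ_\ell$, because $H^0(\BQ_\ell,\BQ_3(2))=0$. Unramified local classes with values in $M_\psi$ are trivial at every prime. By local duality, the reciprocity law for the cup product with $y$ is therefore a nontrivial condition on the image of the last map.
\end{proof}

\begin{lemma}\label{explicit}
Let $\chi=1$ and $k=\BF_p$. If $p\geq5$, then $\Sel_\cD$ has a basis $(\xi_\ell)$ indexed by the $\ell\in\cD$ with $\ell\equiv\pm1\bmod p$, where $\xi_\ell$ is ramified exactly at $\ell$. If $p=3$, then $\Sel_\cD$ consists of the Kummer classes of the integers $\prod_{\ell\in\cD}\ell^{x_\ell}\equiv\pm1\bmod9$.
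\end{lemma}
\begin{proof}
For $p\geq5$ the classes $\xi_\ell$ exist by class field theory; they cut out the fields $K_\ell$ of \cite[\S1.4.4]{WWE}. They span by \eqref{loc}, whose first term vanishes. For $p=3$ we have $\BF_3(\omega^{-1})=\mu_3$. A class unramified at $3$ is trivial there, and the cubes in $\BZ_3^\times$ are the units which are $\pm1$ modulo $9$.
\end{proof}

\section{The Tate module}

Put $T=\BT_\fm$, which is an $\CO$-algebra, and $H=\Ta_p(J)_\fm$. Then $H\otimes\BQ$ is free of rank two over $T\otimes\BQ$. The group $G$ acts on it with determinant $\kappa$ and with a trace $t:G\to T$ satisfying $t(\Frob_r)=T_r$ for $r\neq p$. The Weil pairing twisted by $w_N$ is a perfect $G$-equivariant pairing $H\times H\to\BZ_p(1)$ for which $T$ is self-adjoint. See \cite[Chapter 1]{DDT} for these facts. In particular
\begin{equation}\label{dual}
J[\fm^\infty]\cong\Hom(H,\mu_{p^\infty}),\qquad J[\fm]\cong\Hom(H/\fm H,\mu_p).
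\end{equation}

Since $\fm$ is ordinary, there is a $G_p$-stable $T$-submodule $H^-$ on which $I_p$ acts by $\kappa$, such that $H/H^-$ is torsion-free and unramified \cite{Wiles88}. Frobenius acts on this quotient by $U_p$ if $p\mid N$, and by the unit root of $X^2-T_pX+p$ if $p\nmid N$. Fix $\tau\in I_p$ with $\kappa(\tau)=-1$. Then $H=H^-\oplus H^+$, where $\tau$ acts on $H^\pm$ by $\pm1$. Both summands are isotropic, so $H^+\cong\Hom(H^-,\BZ_p)$.

\begin{lemma}\label{free}
The $T$-module $H^-$ is free of rank one.
\end{lemma}
\begin{proof}
We recall the argument of \cite[II.14]{Mazur} and \cite[\S2.1]{Wiles95}. Let $\CX$ be the Deligne--Rapoport model of $X_0(N)$ over $\BZ_p$, with dualizing sheaf $\Omega$. The $\fm$-part of the formal group of $\mathrm{Pic}^0(\CX)$ is of multiplicative type and has Tate module $H^-$. Thus
\[H^-\otimes\overline\BF_p\cong H^1(\CX_{\overline\BF_p},\CO_\CX)_\fm.\]
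By Serre duality and conjugation by $w_N$, the spaces $H^-/\fm H^-$ and $H^0(\CX_{\BF_p},\Omega)[\fm]$ have the same dimension.

An element $g$ of the latter is determined by its $q$-expansion. This is clear if $p\nmid N$. If $p\,\|\,N$, the differentials with zero expansion are the pullbacks by $\beta$ of those on $X_0(N/p)_{\BF_p}$. They are killed by $U_p$ by \eqref{degen}, whereas $U_p\notin\fm$. So $g\mapsto(x\mapsto a_1(xg))$ is an injection into $\Hom(k,\BF_p)$, and $H^-$ is cyclic. It is faithful because $H$ is faithful and $H^+$ is dual to $H^-$.
\end{proof}

It follows that $H^+$ is the dualizing module of $T$. Hence $\End_T(H^+)=T$, and $T$ is Gorenstein if and only if $\dim_kJ[\fm]=2$. So the last assertion of Theorem \ref{main} follows from the first.

Choose a basis $e$ of $H^-$. For $\sigma\in G$ and $x\in H^+$ write
\[\sigma e=a(\sigma)e+b(\sigma),\qquad \sigma x=c(\sigma,x)e+d(\sigma)x,\]
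with $a(\sigma),c(\sigma,x),d(\sigma)\in T$ and $b(\sigma)\in H^+$. Then $b$ vanishes on $G_p$, and
\begin{gather}
a(\sigma)+d(\sigma)=t(\sigma),\qquad d(\sigma)-a(\sigma)=t(\sigma\tau),\label{trace}\\
a(\sigma\sigma')=a(\sigma)a(\sigma')+c(\sigma,b(\sigma')),\label{mult}\\
a(\sigma)d(\sigma)-c(\sigma,b(\sigma))=\kappa(\sigma),\qquad c(\sigma,x)y=c(\sigma,y)x.\label{det}
\end{gather}
The last identity holds because $H^+\otimes\BQ$ is free of rank one. By \eqref{trace} we have $d\equiv\chi\bmod\fm$, and so $T_p\equiv\chi(p)\bmod\fm$. Put
\[B=\sum_{\sigma\in G}T\,b(\sigma)\subset H^+,\qquad L=Te\oplus B.\]
Thus $L$ is the $T[G]$-submodule of $H$ generated by $e$.

\begin{lemma}\label{local}
The conductor $f$ of $\chi$ satisfies $f^2\mid N$. Let $\ell\,\|\,N$ with $\ell\neq p$, let $F\in G_\ell$ be a lift of Frobenius, and let $\gamma\in I_\ell$. Then on $H$
\[U_\ell^2-t(F)U_\ell+\ell=0,\qquad(\gamma-1)(F-U_\ell)=0.\]
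In particular $u_\ell$ is $\chi(\ell)$ or $\ell\bar\chi(\ell)$, and it is nonzero.
\end{lemma}
\begin{proof}
The Artin conductor of $\rho_\fm$ is $f^2$, and it divides $N$ \cite{Carayol}. The $\ell$-old part of $H\otimes\BQ$ is unramified at $\ell$, and there the first identity follows from \eqref{degen}. The $\ell$-new part is an extension of $\nu$ by $\kappa\nu$, where $\nu$ is unramified and $\nu(F)=U_\ell$ is an involution \cite[\S3]{Ribet90}. Both identities follow.
\end{proof}

\begin{remark}\label{nonord}
Suppose for a moment that $p\,\|\,N$ and that $\fm$ is an Eisenstein prime containing $U_p$. Then all forms belonging to $\fm$ are $p$-old. They come from the Eisenstein prime $\fm'$ of level $N/p$ with the same eigenvalues away from $p$. Let $\varrho$ be the nonunit root of $X^2-T_pX+p$ in the completed Hecke algebra $T'$ at $\fm'$. By \eqref{degen}, the map $x\mapsto\alpha^*\varrho x-\beta^*x$ sends $J_0(N/p)[\fm'^\infty]$ to $J[\fm^\infty]$. It is injective by Proposition \ref{known}(2), and hence bijective because the coranks agree. The induced map $\BT_\fm\to T'$ is onto, since its image contains $d(\Frob_p)$ by \eqref{trace}, and hence $T_p$. Therefore $J[\fm]\cong J_0(N/p)[\fm']$.
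\end{remark}

\section{Integrality and the Shimura subgroup}

We use two theorems on subgroups of $\mathrm{SL}_2(\BZ)$. By \cite[Theorem 1]{CDT}, a holomorphic modular form of integral weight for a subgroup of finite index, with expansion in $\BZ[[q]]$, is a form for a congruence subgroup. By \cite{Woh}, a congruence subgroup which contains $-1$ and whose cusp widths all divide $N$ contains $\Gamma(N)$.

\begin{proposition}\label{lift}
Assume $p$ is odd and $p^2\nmid N$. Let $\pi:A\to J$ be an isogeny over $\BQ$ of $p$-power degree whose kernel is unramified at $p$. Then $\pi(\Ta_p(A))$ contains the image of $H_1(X_1(N),\BZ_p)$ in $H_1(X_0(N),\BZ_p)=\Ta_p(J)$.
\end{proposition}
\begin{proof}
Let $\CA$ and $\CJ$ be the N\'eron models over $\BZ$. We first show that $\pi$ induces an isomorphism $\Lie(\CA)\to\Lie(\CJ)$. This is clear over $\BZ[1/p]$. At $p$ the reduction is semi-abelian, so $\pi$ induces an isogeny of formal groups of finite height over $\BZ_p$. The points of its kernel are defined over an unramified extension of $\BQ_p$. Since $p$ is odd, a formal group has no nonzero torsion point over such an extension. So this isogeny has degree one, and the claim follows. Hence $\pi$ identifies the formal completions of $\CA$ and $\CJ$ along their zero sections.

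Let $\varphi:X_0(N)\to J$ be the Abel--Jacobi map with $\varphi(\infty)=0$. The cusp $\infty$ lies in the smooth locus of the standard model of $X_0(N)$ over $\BZ$, and the completion along it is $\mathrm{Spf}\,\BZ[[q]]$ (see the proof of \cite[Proposition 2]{Ed91}). By the N\'eron property, $\varphi$ defines a point of the formal completion of $\CJ$ with values in $\BZ[[q]]$. This point lifts to the formal completion of $\CA$. The lift is the $q$-expansion of the holomorphic map $\Psi:\BH\to A(\BC)$ which lifts $\varphi$ and tends to $0$ at $i\infty$.

The scheme $\CA$ is quasi-projective \cite[\S6.4]{BLR}. Embed it in $\BP^m_\BZ$, with coordinates chosen so that the zero section is $(1:0:\dots:0)$. Then the meromorphic functions $g_i=(x_i/x_0)\circ\Psi$ have expansions in $\BZ[[q]]$, and they determine $\Psi$. The stabilizer $\Gamma'$ of $\Psi$ in $\Gamma_0(N)$ is the kernel of
\[\Gamma_0(N)\longrightarrow H_1(X_0(N),\BZ)/\pi_*H_1(A,\BZ).\]
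It has finite index, and it contains $-1$ and all parabolic elements of $\Gamma_0(N)$.

The curve of $\Gamma'$ is a component of $X_0(N)\times_JA$, and the $g_i$ are rational functions on it defined over $\overline\BQ$. So there are a nonzero $Q\in\BZ[X]$ and an integer $h$ such that every $\Delta^hQ(j)g_i$ is a holomorphic modular form for $\Gamma'$ with expansion in $\BZ[[q]]$. By \cite{CDT}, the $g_i$ are invariant under a congruence subgroup. Thus $\Gamma'$ is a congruence subgroup. By \cite{Woh} it contains $\Gamma(N)$, and hence $\Gamma_1(N)$. So $\Psi$ factors through $X_1(N)$, which proves the proposition.
\end{proof}

\begin{corollary}\label{quotient}
Under \eqref{dual}, the annihilator of $L$ is $\Sigma[\fm^\infty]$. Thus $S=H/L=H^+/B$ is $\Sigma^\vee\otimes\BZ_p$ if $\fm$ is exceptional, and is zero otherwise. In particular $G$ acts trivially on $S$, and $B$ is a faithful $T$-module.
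\end{corollary}
\begin{proof}
Let $L'\subset H$ be the annihilator of $\Sigma[\fm^\infty]$. By the definition of $\Sigma$, it is the $\fm$-part of the image of $H_1(X_1(N),\BZ_p)$. The group $G$ acts trivially on $H/L'$ and $\tau e=-e$, so $L\subset L'$.

Conversely, for each $n$ the Galois module $H/(L+p^nH)$ is unramified at $p$, since it is a quotient of $H/H^-$. It is the kernel of an isogeny $A\to J$ as in Proposition \ref{lift}. So $L'\subset L+p^nH$ for all $n$, and $L'=L$.
\end{proof}

\section{The Eisenstein congruence}

Write $V_d$ for the operator $g(z)\mapsto g(dz)$. The following lemma is known for $p\geq5$; see \cite[\S2]{Yoo3}.

\begin{lemma}\label{one}
If $\fm$ is exceptional, some prime $\ell\mid N$ is $1$ modulo $p$.
\end{lemma}
\begin{proof}
Let $E_2=1-24\sum\sigma_1(n)q^n$. By duality between $\BT$ and cusp forms, there is a cusp form $g$ over $\BZ_p$ with $a_n(g)\equiv T_n\bmod\fm$ for all $n$. Then
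\[-24g\equiv\prod_{\ell\mid N}(1-V_\ell)E_2=\prod_{\ell\mid N}(1-\ell^{-1})\cdot E_2+g'\pmod{24p\BZ_p}.\]
Here $g'$ is a modular form of weight two and level $N$ over $\BZ_p$, because $V_dE_2-E_2/d$ is one for each $d\mid N$.

If no $\ell$ is $1$ modulo $p$, then $E_2$ is the expansion of a form of weight two and level $N$ over $\BZ_p/24p$. Since $E_2$ is a $p$-adic modular form of weight two and level one \cite[Appendix 2]{Katz}, the $q$-expansion principle shows that this form has level one. A holomorphic form of level one and weight two is a constant multiple of the coefficient $a_2$ of $y^2=x^3+a_2x^2+a_4x+a_6$. Invariance under translations of $x$ forces the constant to be killed by $3$. So $3E_2\equiv0\bmod24p\BZ_p$, which is false.
\end{proof}

\begin{proposition}\label{congruence}
Suppose $n=v(\lambda)\geq1$. Then there is an $\CO$-algebra homomorphism $T\to\CO/p^n$ sending $T_r$ to $\chi(r)+r\bar\chi(r)$ for all $r\nmid Np$.
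\end{proposition}
\begin{proof}
It suffices to find such a homomorphism on $\BT$ which lifts $\BT\to k$. Let $\CC$ be the set of primes $\ell\mid N$ with $\ell\neq p$ and $u_\ell\neq\ell\bar\chi(\ell)$.

First assume $\chi=1$ and $\CC=\emptyset$. Then $N$ is squarefree by \eqref{reduced}. Take $\ell=p$ if $p\mid N$, and otherwise take $\ell$ as in Lemma \ref{one}. The $p$-part of the order of $C_\ell$ is $p^n$ by Proposition \ref{known}(3), and the action of $\BT$ on $C_\ell$ gives the homomorphism.

In the remaining cases we use an Eisenstein series. All primes dividing $f$ lie in $\cD$. Let $\chi'$ be the character which equals $\chi$ on integers prime to $\cD$ and is zero on the others. Using Hecke's summation, define
\[E'(z)=\frac{f^2}{2(2\pi i)^2\,\mathfrak g(\chi)}\sum_{(x,y)\in\BZ^2\smallsetminus\{0\}}\frac{\chi'(x)\chi(y)}{(xfz+y)^2},\]
where $\mathfrak g$ denotes the Gauss sum. Its $m$-th Fourier coefficient, for $m\geq1$, is $\sum_{d\mid m}\chi'(m/d)\bar\chi(d)d$. It is holomorphic, apart from a multiple of $1/\mathrm{Im}\,z$ when $\chi=1$. That term is killed by any $1-\ell V_\ell$, so
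\[E=\prod_{\ell\in\CC}\bigl(1-\ell\bar\chi(\ell)V_\ell\bigr)E'\]
is holomorphic. It has trivial character, and its level is
\[f^2\prod_{\ell\in\cD,\ \ell\nmid f}\ell\ \prod_{\ell\in\CC}\ell.\]
By \eqref{reduced} and Lemma \ref{local}, this divides the prime-to-$p$ part $N_0$ of $N$. The Euler product of $E$ shows that it is a normalized eigenform of level $N_0$, with $T_r$-eigenvalue $\chi(r)+r\bar\chi(r)$ and with $U_\ell$-eigenvalue lifting $u_\ell$.

The constant term of $E'$ at a cusp comes from the pairs $(x,y)$ for which $-y/xf$ is that cusp. They are the multiples of a primitive pair $(x_0,y_0)$, and their contribution to the sum is
\[\frac{2\chi'(x_0)\chi(y_0)}{\gcd(x_0f,y_0)^2}\,L(2,\psi)\prod_{\ell\in\cD}\bigl(1-\psi(\ell)\ell^{-2}\bigr).\]
The greatest common divisor divides $f$. Also $L(2,\psi)=-2\pi^2\mathfrak g(\psi)f_\psi^{-2}L(-1,\bar\psi)$, where $f_\psi$ is the conductor of $\psi$, and the Gauss sums are $p$-adic units. So every constant term of $E'$ is divisible by $\lambda$. The same holds for $E$, since each constant term of $V_\ell g$ is $1$ or $\ell^{-2}$ times a constant term of $g$.

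The curve $X_0(N_0)$ is smooth and proper over $\CO$. The differential $E\,dq/q$ on it has at most simple poles at the cusps, with residues divisible by $p^n$. So it is regular modulo $p^n$, and its reduction lifts to a cusp form $g$ over $\CO$. The map $x\mapsto a_1(xg)\bmod p^n$ is a ring homomorphism on the Hecke algebra of level $N_0$. If $N=N_0$ we are done. If $N=pN_0$, we use the ordinary $p$-stabilization, which sends $U_p$ to the unit root of $X^2-T_pX+p$.
\end{proof}

\section{The extension classes}

\begin{proposition}\label{classes}
The map sending $\phi$ to the class of the cocycle $\sigma\mapsto\chi\omega^{-1}(\sigma)\phi(b(\sigma))$ is an isomorphism
\[\Hom_k(B/\fm B,k)\cong\Sel_\cD.\]
Moreover $v(\lambda)\geq1$.
\end{proposition}
\begin{proof}
Let $I\subset T$ be an ideal such that $T/I=\CO/p^n$ with $n\geq1$ and $t\equiv\chi+\bar\chi\kappa\bmod I$. By \eqref{trace} we have $a\equiv\bar\chi\kappa$ and $d\equiv\chi$ modulo $I$. Then \eqref{mult} gives $c(\sigma,B)\subset I$. So there is an exact sequence of $G$-modules
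\begin{equation}\label{ext}
0\longrightarrow(B/IB)(\chi)\longrightarrow L/IL\longrightarrow(T/I)(\bar\chi\kappa)\longrightarrow0.
\end{equation}
Its cocycle is $\tilde b=\chi\kappa^{-1}b\bmod IB$, with values in $(B/IB)(\psi\kappa^{-1})$.

This cocycle vanishes on $G_p$, and on $I_r$ for $r\nmid Np$. Let $\ell\mid N$ be outside $\cD\cup\{p\}$. Then $\ell\,\|\,N$ and $a(F)-U_\ell$ is a unit. For $\gamma\in I_\ell$, Lemma \ref{local} gives
\[0=(\gamma-1)(F-U_\ell)e=(a(F)-U_\ell)\,b(\gamma)\quad\text{in }L/IL.\]
So $\tilde b$ vanishes on $I_\ell$ as well. We obtain a map
\begin{equation}\label{inj}
\Hom_\CO(B/IB,K/\CO)\longrightarrow\Sel_\cD(M_\psi),\qquad\phi\longmapsto[\phi\circ\tilde b].
\end{equation}
If $\phi\circ\tilde b$ is the coboundary of $y$, evaluating at $\tau$ gives $2y=0$, so $\phi\circ\tilde b=0$. The values of $\tilde b$ generate $B/IB$ over $\CO$. Hence \eqref{inj} is injective.

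First take $I=\fm$. Since $B\neq0$, the Selmer group is nonzero, and Proposition \ref{selmer} gives $v(\lambda)\geq1$. Now take for $I$ the kernel of the homomorphism in Proposition \ref{congruence}, so that $n=v(\lambda)$. As $B$ is faithful, its Fitting ideal over $T$ is zero. So the Fitting ideal of $B/IB$ over $\CO/p^n$ is zero, and $B/IB$ has length at least $n$. By Proposition \ref{selmer}, the map \eqref{inj} is bijective. Taking $p$-torsion proves the proposition, because $\fm=(p,I)$.
\end{proof}

\begin{corollary}\label{Z}
Let $Z=\{P\in J[\fm^\infty]:\fm P\subset\Sigma\}$. Then $Z/\Sigma[\fm^\infty]\cong V(\Sel_\cD)$.
\end{corollary}
\begin{proof}
By Corollary \ref{quotient}, $Z$ is the annihilator of $\fm L$, and the quotient is $\Hom(L/\fm L,\mu_p)$. Now dualize \eqref{ext} for $I=\fm$ and apply Proposition \ref{classes}.
\end{proof}

If $\fm$ is not exceptional, then $\Sigma[\fm^\infty]=0$ and $Z=J[\fm]$. This proves Theorem \ref{main} in that case.

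\section{The exceptional ideals}

In this section $\fm$ is exceptional. Thus $N$ is squarefree and prime to $p$, $k=\BF_p$, and $\cD$ consists of all primes dividing $N$. For $M\mid N$ write $\Sel_M$ for the Selmer group attached to the set of primes dividing $M$.

Choose $\ell\mid N$ with $\ell\equiv1\bmod p$. Since $v(\lambda)\geq1$, the class $C_\ell$ has a multiple $P$ of order $p$, and $P$ is a rational point of $J[\fm]$. Pairing with $P$ is a nonzero equivariant map $H/\fm H\to\mu_p$. It kills $H^+$, as the action of $\tau$ shows. So $\fm e\oplus H^+$ is $G$-stable, that is,
\begin{equation}\label{cm}
c(\sigma,x)\in\fm\qquad(\sigma\in G,\ x\in H^+).
\end{equation}

By \eqref{dual}, $J[\fm]$ is therefore an extension of $\Hom(H^+/\fm H^+,\BF_p)\otimes\mu_p$ by $\BZ/p$. Up to sign, its pullback along a functional $\phi$ has the class attached to $\phi|_B$ in Proposition \ref{classes}. This class is zero exactly when $\phi$ factors through $S$. Hence
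\begin{equation}\label{Y}
J[\fm]\cong\Sigma[p]\oplus V(Y),
\end{equation}
where $Y\subset\Sel_N$ corresponds to the functionals on $B/\fm B$ which kill $B\cap\fm H^+$. We must show that $Y=\Sel_\fm$. Note that if $V(Y')$ embeds in $J[\fm]$, then $Y'\subset Y$.

\begin{proposition}\label{two}
If at least two primes dividing $N$ are $1$ modulo $p$, then $Y=\Sel_N$.
\end{proposition}
\begin{proof}
Let $\ell$ be one of these primes and let $M=N/\ell$. We first prove that $\Sel_M\subset Y$. We may assume $\Sel_M\neq0$. By Propositions \ref{selmer} and \ref{known}(3), the elements $p$, $T_r-r-1$ and $U_{\ell'}-\ell'$ then generate a maximal ideal at level $M$, which is exceptional.

In this paragraph we work at level $M$. Put $\eta=T_\ell-\ell-1$ and $F=\Frob_\ell$. By \eqref{trace} and \eqref{det}, for $x\in H^+$,
\[\eta x=c(F,x)\,b(F)-(1-a(F))(1-d(F))x.\]
The first term is in $\fm B$ by \eqref{cm}. So is the second: we have $a(F)\equiv\ell\equiv1\bmod\fm$, and $(1-d(F))x\in B$ because $G$ acts trivially on $S$. Also $\eta e\in\fm e$. Hence $\eta H\subset\fm L$, and $\eta$ kills the group $Z\subset J_0(M)$ of Corollary \ref{Z}.

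The map $\iota=\alpha^*-\beta^*:J_0(M)\to J_0(N)$ has kernel $\Sigma(M)$. So $\iota(Z)$ is isomorphic to $V(\Sel_M)$, and it is killed by $p$, by $T_r-r-1$ for $r\nmid N$, and by $U_{\ell'}-\ell'$ for $\ell'\mid M$. By \eqref{degen} we have $(U_\ell-1)\iota=\alpha^*\eta$, so it is also killed by $U_\ell-1$. Thus $\iota(Z)\subset J[\fm]$, and $\Sel_M\subset Y$.

Now let $\ell_1,\ell_2$ be two primes as in the statement. By Lemma \ref{explicit},
\[\Sel_{N/\ell_1}+\Sel_{N/\ell_2}=\Sel_N,\]
unless $p=3$ and $\ell_1,\ell_2$ are precisely the primes dividing $N$ which are not $\pm1$ modulo $9$. In that case put $M=\ell_1\ell_2$. Then $\Sel_M$ is a line and $\Sel_N=\Sel_{N/\ell_1}\oplus\Sel_M$. As before there is an exceptional ideal of level $M$. Since $\Sigma(M)$ has order prime to $3$, its kernel is $V(\Sel_M)$ by Corollary \ref{Z}.

Apply to this kernel the maps $\ell'\alpha^*-\beta^*$ for $\ell'\mid N/M$, one after another. By \eqref{degen}, each sends a point with $T_{\ell'}=\ell'+1$ to a point with $U_{\ell'}=\ell'$, so the final image lies in $J[\fm]$. The kernel of each map lies in a Shimura subgroup, while the only simple submodule of $V(\Sel_M)$ is $\BZ/3$. So $V(\Sel_M)$ embeds in $J[\fm]$, and again $Y=\Sel_N$.
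\end{proof}

From now on $\ell$ is the only prime dividing $N$ which is $1$ modulo $p$. If $N=\ell$, then $\Sel_\fm=0$, and Theorem \ref{main} is Mazur's result $J[\fm]\cong\BZ/p\oplus\mu_p$ \cite[II.16]{Mazur}. So we assume $N\neq\ell$. Then $S\cong\BZ_p/(\ell-1)$.

\begin{lemma}\label{toric}
There is an $x\in H^+$ whose image generates $S$, such that $U_\ell x=x$ and
\[b(\sigma)=(\kappa(\sigma)-d(\sigma))x\qquad(\sigma\in G_\ell).\]
\end{lemma}
\begin{proof}
The reduction of $X_0(N)$ modulo $\ell$ consists of two copies of $X_0(N/\ell)$ crossing at the supersingular points \cite{DR}. The thickness $w_y$ of a crossing point $y$ is $1$, $2$ or $3$. It is prime to $p$, since $j=0$ is ordinary when $\ell\equiv1\bmod3$. We claim that neither $P$ nor a generator of $\Sigma[p]$ lies in the identity component of the N\'eron model at $\ell$.

By \cite[\S9.6]{BLR} and Eichler's mass formula, the $p$-part of the component group is the quotient of $\BZ_p$ by
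\[\sum_y\frac1{w_y}=\frac{\ell-1}{12}\prod_{\ell'\mid N/\ell}(\ell'+1).\]
It is generated by the image of $C_\ell$, because the cusps $0$ and $1/\ell$ lie on different components. No $\ell'$ is $1$ modulo $p$, so its order is the $p$-part of the order of $C_\ell$. This proves the claim for $P$.

If $\Sigma[p]$ lay in the identity component, the degree $p$ subcovering of $X_1(N)\to X_0(N)$ would extend to an \'etale covering of the Deligne--Rapoport model, after a finite extension of $\BZ_\ell$. But over one component it is the degree $p$ quotient of the Igusa covering. The Igusa covering has ramification index $(\ell-1)/2w_y$ at $y$ \cite[Chapter 12]{KM}, so this quotient is ramified. The claim follows.

Let $H^t\subset H$ be the toric part at $\ell$. The involution $U_\ell$ of $H^t$ is $1$ modulo $\fm$, so it is the identity, and $G_\ell$ acts on $H^t$ by $\kappa$ \cite[\S3]{Ribet90}. By the claim and Grothendieck's orthogonality theorem \cite[IX, 2.4]{SGA7}, $H^t$ pairs nontrivially with $P$ and with $\Sigma[p]$. A group is not the union of two proper subgroups, so some $h\in H^t$ pairs nontrivially with both. After multiplying by a unit of $T$ we have $h=e+x$, where $x\in H^+$ generates $S$. The $H^+$-components of $U_\ell h=h$ and $\sigma h=\kappa(\sigma)h$ are the required identities.
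\end{proof}

\begin{proposition}\label{single}
The space $Y$ consists of the classes in $\Sel_N$ which are trivial over $\BQ_\ell$.
\end{proposition}
\begin{proof}
Put $B'=\fm B+\sum_{\sigma\in G_\ell}T\,b(\sigma)$. Since $\omega$ is trivial on $G_\ell$, the classes trivial over $\BQ_\ell$ correspond to the functionals on $B$ which kill $B'$. So we must prove that $B'=B\cap\fm H^+$. Lemma \ref{toric} gives $B'\subset\fm H^+$.

Let $W=H^+/B'$. By \eqref{cm}, $W=(\fm e\oplus H^+)/(\fm e\oplus B')$ is a $G$-module, on which $\sigma$ acts as the scalar $d(\sigma)$. As $d\equiv1\bmod\fm$, the action factors through an abelian $p$-group. The module $W$ is generated by $x$ and $B/B'$, and $\fm$ kills $B/B'$. So Lemma \ref{toric} shows that $W$ is killed by $U_\ell-1$, and by $d(\sigma)-\kappa(\sigma)$ for $\sigma\in G_\ell$.

In particular $W$ is unramified at $\ell$. It is unramified at $p$, where $d$ describes the action on $H/H^-$, and at all primes not dividing $Np$. It is unramified at each $\ell'\mid N/\ell$ by class field theory, since $p\nmid\ell'(\ell'-1)$. Hence $G$ acts trivially on $W$. Taking for $\sigma$ a Frobenius element at $\ell$, we find $(\ell-1)W=0$.

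By \eqref{det} and \eqref{cm}, $c(\sigma,b(\sigma))$ kills $W$. So $a=\kappa$ and $t=1+\kappa$ on $W$. Thus $T_r=r+1$ on $W$ for $r\neq p$, and also $T_p=d(\Frob_p)+p\,d(\Frob_p)^{-1}=p+1$. For $\ell'\mid N/\ell$, Lemma \ref{local} gives $(U_{\ell'}-1)(U_{\ell'}-\ell')=0$ on $W$, and the first factor is a unit.

Therefore $T$ acts on $W$ through $\BZ_p/(\ell-1)$. The quotient $S$ of $W$ is free over this ring, so $W\cong S\oplus B/B'$ as $T$-modules. It follows that $B/B'$ injects into $W/\fm W=H^+/\fm H^+$, as required.
\end{proof}

Lemma \ref{one}, equation \eqref{Y} and Propositions \ref{two} and \ref{single} complete the proof of Theorem \ref{main}. Corollary \ref{rational} follows from it by Lemma \ref{explicit} and Proposition \ref{known}(1).

\section{Examples}

(1) Let $p=3$. At level $20$ we have $\chi=1$, $u_2=0$ and $u_5=-1$. So $\cD=\{2,5\}$, and $\Sel_\fm$ is generated by the class of $10$. The theorem says that $J_0(20)[3]$ is a nonsplit extension of $\mu_3$ by $\BZ/3$ which cuts out $\BQ(\mu_3,\sqrt[3]{10})$. Indeed $X_0(20)$ is the curve $y^2=x^3+x^2+4x+4$, of discriminant $-4^3\cdot10^2$.

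At level $14$ the Eisenstein prime above $3$ is exceptional. The group $\Sel_\cD$ is generated by the class of $28$, which is ramified at $7$. So $\Sel_\fm=0$ and $J_0(14)[3]\cong\mu_3\oplus\BZ/3$, in agreement with the discriminant $-28^3$ of $X_0(14)$.

\smallskip
(2) Let $p=3$ and $N=7\cdot13\cdot19$, and let $\fm$ be the exceptional ideal. Then $\Sigma[3]\cong\mu_3$, and $\Sel_\fm$ has as a basis the classes of $19$ and $91$. Hence $\dim J_0(1729)[\fm]=4$, and this module cuts out $\BQ(\mu_3,\sqrt[3]{19},\sqrt[3]{91})$.

\smallskip
(3) Let $p=5$. The class $\xi_{19}$ is nontrivial over $\BQ_{11}$ \cite[Example 1.6]{Yoo3}, so the exceptional ideal of level $11\cdot19$ has a two-dimensional kernel. Thus the level $11^2\cdot19$ is a case of Yoo's conjecture to which the criterion \cite[Theorem 1.5]{Yoo3} does not apply. For $\chi=1$, $u_{11}=0$ and $u_{19}=-1$, we get $J[\fm]\cong V(\langle\xi_{11},\xi_{19}\rangle)$, of dimension $3$.

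\smallskip
(4) Let $N=\ell^2$ with $\ell\neq p$, and let $\fm$ be an Eisenstein prime with $\chi^2\neq1$. The local term in \eqref{loc} vanishes, so $\Sel_\fm$ consists of the everywhere unramified classes. If $\mathrm{Cl}$ is the class group of the field cut out by $\chi^2$ and $\omega$, then
\[\dim_kJ[\fm]=1+\dim_k\Hom_G\bigl(\mathrm{Cl},k(\chi^2\omega^{-1})\bigr).\]
So multiplicity one holds for $\fm$ exactly when the $\chi^2\omega^{-1}$-part of $\mathrm{Cl}\otimes\CO$ is cyclic.

\end{document}
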